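\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{ques}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Completing a matrix to a generating pair of $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 3$. We prove that $g\in\SL(n,\Z)$ belongs to a generating pair of $\SL(n,\Z)$ if and only if it is non-scalar modulo every prime. More generally, every non-central $g$ has a partner $h$ such that $\langle g,h\rangle$ contains the principal congruence subgroup of level $N^5$, where $N$ is the largest integer modulo which $g$ is scalar. We also extend Meiri's theorem on unipotent partners from matrices whose minimal polynomial has degree $n$ to all those whose minimal polynomial has degree at least four, and we show that it does not extend to all non-central matrices.
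\end{abstract}

\maketitle

\section{introduction}

Throughout, $n\ge3$ and $\Gamma(m)$ is the kernel of $\SL(n,\Z)\to\SL(n,\Z/m\Z)$. A matrix is \emph{regular} if its minimal polynomial has degree $n$, or equivalently if all its complex eigenspaces are lines. Meiri \cite{Me17} proved that for each regular $g\in\SL(n,\Z)$ there is a unipotent $u\in\SL(n,\Z)$ such that all the groups $\langle g,u^m\rangle$, $m\ge1$, have finite index. This answered Lubotzky's question \cite{Lu86} on the existence of arbitrarily deep two-generated subgroups of finite index. It says nothing about the other elements, and it does not control the index.

\begin{ques}\label{ques}
Which elements of $\SL(n,\Z)$ belong to a pair that generates a finite index subgroup? Which belong to a pair that generates the whole group?
\end{ques}

Besides Meiri's theorem, the following results bear on this question:
\begin{enumerate}
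\item Gow--Tamburini, \cite{GT93}: For $n\ne4$, a unipotent Jordan block and its transpose generate $\SL(n,\Z)$.
\item Guralnick--Kantor, \cite{GK00}: Finite simple groups are $\frac32$-generated, that is, each non-trivial element belongs to a generating pair. This applies to the quotients $\PSL(n,\F_p)$ of $\SL(n,\Z)$.
\item Burness--Guralnick--Harper, \cite{BGH21}: A finite group is $\frac32$-generated as soon as all its proper quotients are cyclic. Cox \cite{Co20} showed that this fails for infinite two-generated groups.
\end{enumerate}

For a non-central $g\in\SL(n,\Z)$, let $N(g)\ge1$ be the largest integer modulo which $g$ is scalar. It is the greatest common divisor of the off-diagonal entries and the differences of the diagonal entries. We answer both parts of Question \ref{ques}:

\begin{thm}\label{main}
Let $n\ge3$ and let $g\in\SL(n,\Z)$ be non-central. There is $h\in\SL(n,\Z)$ such that
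$$\langle g,h\rangle\supseteq\Gamma\big(N(g)^5\big).$$
In particular, $g$ belongs to a generating pair of $\SL(n,\Z)$ if and only if it is non-scalar modulo every prime.
\end{thm}

If a prime $p$ divides $N(g)$, then $\langle g,h\rangle$ is abelian modulo $p$ for every $h$. This gives the ``only if'' part, and shows that no prime can be removed from the level. The partner $h$ is always taken from the same $\GL(n,\Z)$-conjugacy class: $(-1)^nh$ is conjugate to the companion matrix of $(x-1)(x^{n-1}-1)$.

The second theorem keeps the full conclusion of Meiri's theorem and weakens both of the above forms of its hypothesis.

\begin{thm}\label{powers}
Let $n\ge3$ and $g\in\SL(n,\Z)$. Assume that the minimal polynomial of $g$ has degree at least $4$, or that every complex eigenspace of $g$ has dimension less than $n/2$. Then there is a unipotent $u\in\SL(n,\Z)$ such that $\langle g,u^m\rangle$ has finite index in $\SL(n,\Z)$ for all $m\ge1$.
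\end{thm}

There are limits to both theorems.

\begin{prop}\label{limits}
Let $g\in\SL(n,\Z)$ be non-central.
\begin{enumerate}
\item[(a)] If $n\ge5$, $h\in\SL(n,\Z)$ and $\langle g,h\rangle\supseteq\Gamma(m)$, then $N(g)^2$ divides $m$.
\item[(b)] Assume that $g-\lambda$ has rank one for some scalar $\lambda$, or that $n=4$ and the minimal polynomial of $g$ is quadratic. Then for every unipotent $u\in\SL(n,\Z)$, the group $\langle g,u^m\rangle$ has infinite index for all large $m$.
\end{enumerate}
\end{prop}

So Theorem \ref{powers} has non-central exceptions in every dimension. Its hypothesis is necessary for $n=3$, and for $n=4$ the words ``less than'' cannot be replaced by ``at most''. We do not determine the best exponent in Theorem \ref{main}. Nor do we complete the classification of the elements with a unipotent partner: the undecided ones have a minimal polynomial of degree $2$ or $3$ and an eigenspace of dimension at least $n/2$.

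We write vectors as columns and functionals as rows. A \emph{transvection} is a matrix $1+v\varphi$ with $v\ne0$, $\varphi\ne0$ and $\varphi(v)=0$. Its \emph{root group} over a field $F$ is $1+Fv\varphi$. The proofs use three known results.
\begin{enumerate}
\item[(A)] Every finite index subgroup of $\SL(n,\Z)$ contains some $\Gamma(m)$ \cite{BLS64,Me65}. For each $k\ge1$, the elementary matrices $e_{i,j}(k)$, $i\ne j$, generate a finite index subgroup \cite{Ti76}.
\item[(B)] An irreducible subgroup of $\SL(n,F)$ generated by root groups either equals $\SL(n,F)$ or preserves a non-degenerate alternating form. This is due to McLaughlin, in \cite{Mc67} for $F\ne\F_2$ and in \cite{Mc69} for $F=\F_2$.
\item[(C)] A non-scalar integer matrix of size $n\ge3$ is $\GL(n,\Z)$-conjugate to a matrix whose $(1,2)$-entry divides all off-diagonal entries and all differences of diagonal entries. This is due to Laffey and Reams \cite{LR94}; see also \cite[Theorem 5.6]{St16}.
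\end{enumerate}
As in \cite{Me17} and in Venkataramana's work \cite{Ve87}, finite index comes from two transvections that generate a Heisenberg group. The new step is the construction of the partners. In Theorem \ref{main}, $h$ is an $(n-1)$-th root of a transvection, placed so that the action of $\langle g,h\rangle$ can be followed modulo all primes at once. In Theorem \ref{powers}, a transvection arises as an iterated commutator of $u^m$ and $gu^mg^{-1}$.

\section{two lemmas on transvections}

If $t=1+v\varphi$ and $t'=1+v'\varphi'$ are transvections and $\varphi(v')=0$, then
\begin{equation}\label{comm}
t'tt'^{-1}t^{-1}=1+\varphi'(v)\,v'\varphi .
\end{equation}
Let $F$ be a field and let $H\le\SL(n,F)$ contain a transvection $t=1+v\varphi$. Consider the following conditions.
\begin{enumerate}
\item[(H1)] $H$ acts irreducibly on $F^n$.
\item[(H2)] $H$ is generated by elements $\delta$, each of which satisfies $\delta v=\pm v$, or satisfies $\varphi(\delta v)\ne0$, or is unipotent. The last option is allowed only in characteristic zero.
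\item[(H3)] There is $\gamma\in H$ with $\varphi(\gamma v)=0$ and $\varphi(\gamma^{-1}v)\ne0$.
\end{enumerate}

\begin{lem}\label{field}
Assume \textup{(H1)} and \textup{(H2)}, and assume \textup{(H3)} if $n\ge4$. Then the root groups of the $H$-conjugates of $t$ generate $\SL(n,F)$.
\end{lem}

\begin{proof}
Let $T$ be the normal closure of $t$ in $H$. By Clifford's theorem, $F^n$ is a sum of irreducible $T$-modules. Choose one of them, $U$, with $\varphi(U)\ne0$. Any $T$-submodule not contained in $\ker\varphi$ contains $v$. Hence $U$ is the only irreducible $T$-submodule on which $t$ acts non-trivially, and the only one that contains $v$. It follows that $\delta U=U$ if $\delta v=\pm v$ or $\varphi(\delta v)\ne0$. It also follows that distinct $H$-translates of $U$ are non-isomorphic $T$-modules, so there are finitely many of them. Thus every $\delta\in H$ has a positive power preserving $U$. If $\delta$ is unipotent and the characteristic is zero, then $\log\delta$ and $\delta$ preserve $U$ as well. By (H1) and (H2), $U=F^n$.

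By (B), it remains to exclude a $T$-invariant non-degenerate alternating form $\omega$. There is none if $n=3$. If a transvection $1+y\eta$ preserves $\omega$, then $\eta$ is proportional to $\omega(y,\cdot)$. Applied to $t$ and to $\gamma t\gamma^{-1}=1+(\gamma v)(\varphi\gamma^{-1})$, this shows that $\varphi(\gamma v)$ and $\varphi(\gamma^{-1}v)$ vanish simultaneously, contrary to (H3).
\end{proof}

The next lemma is a variant of Venkataramana's criterion \cite{Ve87}.

\begin{lem}\label{index}
If $H\le\SL(n,\Z)$ satisfies \textup{(H1)}, \textup{(H2)} and \textup{(H3)} over $\Q$, then $H$ has finite index in $\SL(n,\Z)$.
\end{lem}

\begin{proof}
By Lemma \ref{field}, $H$ is Zariski-dense in $\SL_n$. Let $P$ be the set of rational vectors $z\in\ker\varphi$ such that $1+kz\varphi\in H$ for some integer $k\ge1$. This is a subspace. It contains $v$, and by \eqref{comm} it contains $v':=\gamma v$. These two vectors are independent, since $\varphi\gamma^{-1}$ vanishes on $v'$ and not on $v$.

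If $\delta\in H$ and $\varphi(\delta^{-1}v)\ne0$, then \eqref{comm} gives $\delta P\cap\ker\varphi\subseteq P$. In particular
$$\varphi(\delta v)\,\delta v'-\varphi(\delta v')\,\delta v\in P .$$
Such $\delta$ are Zariski-dense, so this relation holds for all $\delta\in\SL(n,\Q)$. That group is transitive on pairs of independent vectors, and therefore $P=\ker\varphi$.

Choose $H$-translates $\varphi_1,\dots,\varphi_n$ of $\varphi$ that form a basis, and let $f_1,\dots,f_n$ be the dual basis. For some $k\ge1$, the group $H$ contains all $1+kf_i\varphi_j$ with $i\ne j$. So a $\GL(n,\Q)$-conjugate of $H$ contains all $e_{i,j}(k)$. Since $\GL(n,\Q)$ commensurates $\SL(n,\Z)$, the lemma follows from (A).
\end{proof}

\section{proof of Theorem \ref{main}}

Put $N:=N(g)$ and write $g=\lambda+NG$ with $\lambda\in\Z$ and $G$ integral. Since $\det g=1$, $\lambda$ is prime to $N$.

\subsection*{Step 1: a basis adapted to $g$}
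By (C), there are an integral vector $v$ and an integral functional $\varphi$ with
\begin{equation}\label{start}
\varphi(v)=0,\qquad\varphi(gv)=N .
\end{equation}
Put $w:=Gv$ and $\chi:=\varphi G$, so that $\varphi(w)=\chi(v)=1$. Inside $\Z^n$, put $K:=\ker\varphi$ and $M:=K\cap\ker\chi$. Then $K=\Z v\oplus M$ and $\Z^n=K\oplus\Z w$. As $g^{-1}$ is scalar modulo $N$, we can write
\begin{equation}\label{inverse}
g^{-1}v=\mu v+N(y+dw),\qquad \mu,d\in\Z,\quad y\in M .
\end{equation}
The vector $g^{-1}v$ is primitive, so $\mu$ is prime to $N$. Applying $\varphi g=\lambda\varphi+N\chi$ to \eqref{inverse} and dividing by $N$ gives $\mu\equiv-\lambda d\pmod N$. Hence $d$ is prime to $N$. Moreover,
\begin{equation}\label{ynonzero}
y\not\equiv0\pmod q\quad\text{for every prime }q\mid d .
\end{equation}
Otherwise $v$ would be an eigenvector of $g$ modulo a prime $q\nmid N$, contrary to \eqref{start}.

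We may add to $\varphi$ any integral functional $\xi$ vanishing on $v$ and $w$. This preserves \eqref{start} and replaces $d=\varphi(g^{-1}v)/N$ by $d+\xi(y)$. By \eqref{ynonzero} and the Chinese remainder theorem, we may therefore assume that $\varphi$ was chosen from the start so that
$$\gcd(d,n-1)=1 .$$
In particular $d\ne0$.

Let $\psi$ be the restriction of $N^{-1}\varphi g^{-1}$ to $K$. It is integer-valued and $\psi(v)=d$. For $z\in M$ we have $Gz\in K$ and $0=\psi(gz)=\lambda\psi(z)+N\psi(Gz)$. Thus $\psi(M)\subseteq N\Z$.

We claim that $M$ has a basis $z_1,\dots,z_{n-2}$ for which the vector $z^*:=z_1+(z_1+\dots+z_{n-2})$ has the following properties:
\begin{enumerate}
\item[(i)] if $n\ge4$, then $\psi(z^*)=0$;
\item[(ii)] modulo each prime $q\mid d$, $y$ is a multiple of $z_1$ or of $z^*$.
\end{enumerate}
For $n=3$ any basis will do. For $n\ge4$, first choose a primitive $z^*\in M\cap\ker\psi$. Then choose $z'$ such that $\Z z^*\oplus\Z z'$ is a direct summand of $M$ containing $y$, say $y=\alpha z^*+\beta z'$. Take $k\in\Z$ with $\alpha\equiv k\beta$ modulo every prime that divides $d$ but not $\beta$, and put $z_1:=z'+kz^*$. Then $y=(\alpha-k\beta)z^*+\beta z_1$, which gives (ii). Extend to a basis $z^*,z_1,\dots,z_{n-3}$ of $M$, and put $z_{n-2}:=z^*-z_1-(z_1+\dots+z_{n-3})$. This proves the claim.

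Finally, put $z_{n-1}:=v-(z_1+\dots+z_{n-2})$. Then $z_1,\dots,z_{n-1}$ is a basis of $K$ whose sum is $v$, and $z_1-z_{n-1}=z^*-v$.

\subsection*{Step 2: the element $h$}
Let $D$ be a power of $d$, with positive exponent, such that $D\equiv1\pmod{n-1}$. Put $b:=(1-D)/(n-1)$ and $s:=Dz_1+bv$. Define $\sigma\in\GL(n,\Z)$ by
$$\sigma z_i=z_{i+1}\quad(\text{indices modulo }n-1),\qquad\sigma w=w+s .$$
Then $\sigma v=v$, $\varphi\sigma=\varphi$, $\det\sigma=(-1)^n$, and
$$\sigma^{n-1}w=w+Dv+(n-1)bv=w+v .$$
So $h:=(-1)^n\sigma$ lies in $\SL(n,\Z)$, and
$$t:=h^{n-1}=\sigma^{n-1}=1+v\varphi .$$
Let $\Lambda:=\langle g,h\rangle$ and let $T$ be the normal closure of $t$ in $\Lambda$.

The restrictions to $K$ of the functionals $\chi\sigma^i$, $0\le i\le n-2$, form the basis dual to $z_1,\dots,z_{n-1}$, in some order. Also $\chi\sigma^{n-1}-\chi=\varphi$. Hence
\begin{equation}\label{dual}
\chi,\ \chi\sigma,\ \dots,\ \chi\sigma^{n-1}\quad\text{is a basis of }(\Z^n)^* .
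\end{equation}
In particular, $\sigma$ is conjugate over $\Z$ to the companion matrix of its characteristic polynomial $(x-1)(x^{n-1}-1)$.

Since $d$ divides $\psi(s)=D\psi(z_1)+bd$, there is $l\in\Z$ with $\psi(s+lv)=0$. Put $\gamma:=g^{-1}\sigma t^lg$, so that $(-1)^n\gamma\in\Lambda$. From $gv=\lambda v+Nw$ we get
\begin{equation}\label{gammav}
\gamma v=v+Ng^{-1}(s+lv),\qquad\gamma^{-1}v=v-Ng^{-1}(\sigma^{-1}s+lv).
\end{equation}
As $s-\sigma^{-1}s=D(z^*-v)$, it follows that
\begin{equation}\label{incidence}
\varphi(\gamma v)=0,\qquad\varphi(\gamma^{-1}v)=N^2\kappa,\qquad\kappa:=D\big(\psi(z^*)-d\big).
\end{equation}
If $n\ge4$, then $\kappa=-Dd$. If $n=3$, then $d$ is odd and $z^*=2z_1$, so $\kappa$ is odd. In both cases $\kappa\ne0$. Also $\kappa$ is prime to $N$, because $N$ divides $\psi(z^*)$.

\subsection*{Step 3: the action over $\Q$ and modulo primes not dividing $N$}
Let $F$ be $\Q$ or $\F_q$ with $q\nmid N$. We check the conditions of Section 2 for the image of $\Lambda$ in $\SL(n,F)$.

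Let $W\subseteq F^n$ be a non-zero invariant subspace. If $\varphi$ vanished on $W$, then so would $\varphi g=\lambda\varphi+N\chi$, and hence all $\chi\sigma^i$. This contradicts \eqref{dual}. So $v\in(t-1)W\subseteq W$. Then $W$ contains $w=(gv-\lambda v)/N$, it contains $s=\sigma w-w$, and so it contains $Dz_1$. If $d\ne0$ in $F$, we get $z_1\in W$.

Suppose that $d=0$ in $F$. By \eqref{inverse}, $y\in W$. By \eqref{ynonzero} and (ii), $W$ contains $z_1$ or $z^*$. In the second case it contains $z_1-z_{n-1}$. Applying powers of $\sigma$, we see that all the $z_i$ are congruent modulo $W$. Their sum lies in $W$ and $n-1\ne0$ in $F$, so again $z_1\in W$.

In all cases $W$ contains $w$ and all the $z_i$, which proves (H1). Condition (H2) holds because $hv=\pm v$ and $\varphi(gv)=N$. Over $\Q$, (H3) follows from \eqref{incidence}. Over $\F_q$ with $n\ge4$, it follows from \eqref{incidence} if $q\nmid d$. If $q\mid d$, it holds for the element $g^{-1}$, since $\varphi(g^{-1}v)=Nd$ and $\varphi(gv)=N$.

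By Lemma \ref{index}, $\Lambda$ has finite index in $\SL(n,\Z)$. Over a finite prime field a transvection generates its root group. So by Lemma \ref{field}, $T$ maps onto $\SL(n,\F_q)$ for every prime $q\nmid N$.

\subsection*{Step 4: the level}
Let $T_p$ be the closure of $T$ in $\SL(n,\Z_p)$. The closure of $\langle t\rangle$ in $\prod_p\SL(n,\Z_p)$ is $\prod_p(1+\Z_pv\varphi)$, and the conjugates of $t$ behave in the same way. Hence the closure of $T$ is $\prod_pT_p$. By (A), $\Lambda$ is the intersection of $\SL(n,\Z)$ with the closure of $\Lambda$. It is therefore enough to show, for every $p$, that $T_p$ contains all elements of $\SL(n,\Z_p)$ that are congruent to $1$ modulo $N^5\Z_p$.

Let $p\nmid N$. Then $T_p$ maps onto $\SL(n,\F_p)$, and the $\SL(n,\F_p)$-conjugates of $v\varphi$ span $\mathfrak{sl}(n,\F_p)$. So for each $k\ge1$, the $T$-conjugates of $t^{p^k}=1+p^kv\varphi$ generate the kernel of $\SL(n,\Z/p^{k+1}\Z)\to\SL(n,\Z/p^k\Z)$. Thus $T_p=\SL(n,\Z_p)$. This completes the proof when $N=1$.

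Now let $p\mid N$. Put $R:=\Z_p/N\Z_p$ and, for $k\ge1$,
$$L_k:=\{A\bmod N\mid 1+N^kA\in T_p,\ A\text{ has entries in }\Z_p\}.$$
This is an $R$-submodule of $\mathfrak{sl}(n,R)$, invariant under conjugation by $\sigma$. The identity
$$g(1+N^kA)g^{-1}=1+N^kA+N^{k+1}(GA-AG)g^{-1}$$
shows that $[G,L_k]\subseteq L_{k+1}$. By successive approximation, it suffices to prove that $L_k=\mathfrak{sl}(n,R)$ for all $k\ge5$.

\emph{For $k\ge3$, $L_k$ contains $z\varphi$ for all $z\in K$.} Let $P$ be the set of $z\in K\otimes\Z_p$ with $1+z\varphi\in T_p$. It is a $\sigma$-invariant $\Z_p$-module containing $v$. By \eqref{comm} and \eqref{incidence}, it contains $N^2\kappa\,\gamma v$. By \eqref{gammav}, it contains $N^3f$, where $f:=g^{-1}(s+lv)\in K$. Modulo $p$ and $v$, the vector $f$ equals $\lambda^{-1}Dz_1$. By Nakayama's lemma, $v$ and the vectors $\sigma^if$ span $K\otimes\Z_p$. Hence $N^3K\subseteq P$.

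\emph{For $k\ge4$, $L_k$ contains all trace zero matrices that preserve $K\otimes R$.} For $z\in K$ we have $[G,z\varphi]=Gz\varphi-z\chi$ and $Gz-\chi(z)w\in K$. So $L_k$ contains the matrix
$$A(z,\eta):=z\eta-\eta(z)w\varphi$$
for $\eta=\chi$ and all $z\in K$. Conjugating by $\sigma^{-i}$ and using $\sigma^{-i}w-w\in K$, we get the same for $\eta=\chi\sigma^i$. By \eqref{dual}, we get it for all $\eta$. The matrices $A(z,\eta)$ span the module in question.

\emph{For $k\ge5$, $L_k=\mathfrak{sl}(n,R)$.} The module just obtained is the kernel of the map $A\mapsto\varphi A|_K$ from $\mathfrak{sl}(n,R)$ to $\mathrm{Hom}(K,R)$. This map sends $[G,A(z,\eta)]\in L_k$ to the restriction of $\chi(z)\eta+\eta(z)\chi$. Taking $z=z_1$ and $\eta(z_1)=1$ gives $\chi$. Taking $z=v$ gives $\eta+\eta(v)\chi$ with $\eta$ arbitrary. So $L_k$ maps onto $\mathrm{Hom}(K,R)$, and the theorem is proved. \qed

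\section{proof of Theorem \ref{powers}}

Write $\Q^n=V_1\oplus\dots\oplus V_r$, where the $V_i$ are the cyclic $\Q[g]$-modules given by the invariant factors of $g$. Let $n_1\ge\dots\ge n_r$ be their dimensions. Then $n_1$ is the degree of the minimal polynomial, and $r$ is the largest dimension of a complex eigenspace. The case $r=1$ is Meiri's theorem, so let $r\ge2$. The hypothesis says that $n_1\ge4$ or $\sum_i(n_i-2)>0$. Hence one of the following holds:
$$\text{(I) }n_1\ge4;\qquad\text{(II) }n_1=3,\ n_r\ge2;\qquad\text{(III) }n_1=n_2=3,\ n_r=1 .$$

Let $a_i$ generate $V_i$. Identify $V_i^*$ with the space of functionals that vanish on the other summands. A functional $\alpha_i\in V_i^*$ is determined by any $n_i$ consecutive values of
$$c_i(k):=\alpha_i(g^ka_i),$$
and these values can be prescribed freely. If they are $0,\dots,0,1$, then $\alpha_i$ generates $V_i^*$ under $g$, because the corresponding Hankel matrix is invertible. Call $\alpha_i$ \emph{general} if it generates $V_i^*$ and $c_i(0)c_i(-1)\ne0$. This is a non-empty Zariski-open condition. We choose the $\alpha_i$ as follows.
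\begin{enumerate}
\item[(I)] $c_1(-1)=\dots=c_1(n_1-3)=0$ and $c_1(n_1-2)=1$. For $i\ge2$, $\alpha_i$ is general.
\item[(II)] $c_1(-1)=c_1(0)=0$ and $c_1(1)=1$. For $i\ge2$, $c_i(1-n_i)=\dots=c_i(-1)=0$ and $c_i(0)=1$.
\item[(III)] $c_i(-1)=c_i(0)=0$ and $c_i(1)=1$ for $i=1,2$. For $i\ge3$, $\alpha_i$ is general.
\end{enumerate}
In cases (I) and (III), choose $\xi\in V_1^*$ with $\xi(g^{-1}a_1)=\xi(a_1)=0$ and $\xi(ga_1)=1$. In case (III) this means $\xi=\alpha_1$. In case (II), put $\xi:=0$. With indices modulo $r$, define
$$X_i:=a_{i+1}\alpha_i,\qquad X_*:=a_1\xi,\qquad X:=X_1+\dots+X_r+X_* .$$
Put $Y_i:=gX_ig^{-1}$, $Y_*:=gX_*g^{-1}$ and $Y:=gXg^{-1}$. Put $\varphi:=\alpha_1g^{-1}$. Let $v:=a_1$ in cases (I) and (II), and $v:=a_1+a_2$ in case (III). Then $\varphi(g^kv)=c_1(k-1)$. Since $c_1$ cannot have $n_1$ consecutive zeros,
\begin{equation}\label{oneway}
\varphi(v)=\varphi(gv)=0,\qquad\varphi(g^{-1}v)\ne0 .
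\end{equation}

\begin{lem}\label{lie}
There is $\ell$ such that all products of more than $\ell$ factors from $\{X,Y\}$ vanish, and some iterated Lie bracket of length $\ell$ in $X$ and $Y$ is a non-zero multiple of $v\varphi$.
\end{lem}

\begin{proof}
Expand a word in $X$ and $Y$ as a sum of products of the matrices $X_i,Y_i,X_*,Y_*$. These have rank at most one, so a product is non-zero exactly when any two adjacent factors in it have a non-zero product. A factor of index $i$ can be followed on the right only by one of index $i-1$, where the index $*$ on the right behaves like $r$. The products
$$X_iX_{i-1},\qquad Y_iY_{i-1},\qquad X_iY_{i-1},\qquad Y_iX_{i-1}$$
are non-zero exactly when $c_i(0)$, $c_i(0)$, $c_i(1)$, $c_i(-1)$, respectively, are non-zero. The index $*$ occurs on the left only in $X_*Y_r$ and $X_*Y_*$.

(I) In a non-zero product, $X_1$, $Y_1$ and $Y_*$ can occur only at the right end, and $X_*$ only at the left end. So the inner factors have decreasing indices in $\{2,\dots,r\}$, and the length is at most $\ell:=r+1$. A non-zero product of this length begins with $X_*Y_r$. Hence
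$$(\ad Y)^rX=\pm XY^r=\pm X_*Y_r\cdots Y_1,$$
which is a non-zero multiple of $a_1\varphi$.

(II) The non-zero products are the segments of $X_r\cdots X_1Y_r\cdots Y_1$. Take $\ell:=2r$. The only non-zero word of this length is $X^rY^r$, and it is a multiple of $a_1\varphi$. Its coefficient in $(\ad X)^{r-1}(\ad Y)^rX$ is $\pm1$.

(III) Here $r\ge3$. The factors $Y_1$ and $Y_*$ can occur only at the right end, and $X_1$ and $X_*$ only at the left end. Again the length is at most $\ell:=r+1$. A non-zero product of this length begins with $X_1Y_r$ or $X_*Y_r$ and ends with $X_2Y_1$. So the only non-zero word of length $\ell$ with exactly two letters $X$ is
$$XY^{r-2}XY=(X_1+X_*)\,Y_r\cdots Y_3\,X_2Y_1 ,$$
a non-zero multiple of $(a_1+a_2)\varphi$. Its coefficient in $[X,(\ad Y)^{r-1}X]$ is $-(r-1)$.
\end{proof}

In particular $X$ is nilpotent. Choose $k\ge1$ such that $u:=\exp(kX)$ is integral. Given $m\ge1$, let $\Lambda:=\langle g,u^m\rangle$. In the bracket of Lemma \ref{lie}, replace $X$ and $Y$ by $u^m=\exp(kmX)$ and $gu^mg^{-1}=\exp(kmY)$, and replace Lie brackets by group commutators. All terms of degree greater than $\ell$ vanish, so the result is $1$ plus $(km)^\ell$ times the original bracket. Thus $\Lambda$ contains a transvection $1+cv\varphi$ with $c\ne0$.

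Let $W\subseteq\Q^n$ be a non-zero $\Lambda$-invariant subspace. It is invariant under $g$ and $X$. Suppose that $\varphi$ vanishes on $W$. Then the annihilator of $W$ contains $V_1^*$ and $V_1^*X=\Q(\alpha_r+\xi)$, so it contains $V_r^*$. Since $V_i^*X=\Q\alpha_{i-1}$ for $2\le i\le r$, it contains every $V_i^*$, which is absurd. Hence $\varphi(W)\ne0$, and the transvection shows that $v\in W$.

In cases (I) and (II) this gives $V_1\subseteq W$. In case (III) we have $Xgv=v+a_3$, so $V_3\subseteq W$. In all cases $V_i\subseteq W$ implies $V_{i+1}\subseteq W$, because $a_{i+1}\in V_i+XV_i$. So $W=\Q^n$, and (H1) holds. By \eqref{oneway}, (H2) holds for the generators $g^{-1}$ and $u^m$, and (H3) holds for $\gamma=g$. Lemma \ref{index} completes the proof. \qed

\section{proof of Proposition \ref{limits}}

(a) Suppose that $p^a\mid N(g)$ and $p^{2a}\nmid m$, where $p$ is prime and $a\ge1$. Let $C$ be the module of trace zero matrices over $\Z_p$ that commute with $h$. It is a direct summand of the module of all matrices, and its rank is at least $n-1$. Let $S$ be the group of elements of $\SL(n,\Z)$ that are scalar modulo $p^a$. Each $x\in S$ has the form $\mu(1+p^aA)$ with $\mu\in\Z_p^\times$, and $A$ is determined modulo $p^a$ and scalars. So
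$$\theta(x):=\big(B\mapsto\tr(AB)\bmod p^a\big)$$
defines a homomorphism $\theta\colon S\to\mathrm{Hom}(C,\Z/p^a\Z)$, and $\theta(hxh^{-1})=\theta(x)$.

The group $\langle g,h\rangle\cap S$ is generated by the elements $h^igh^{-i}$ and one power of $h$. Its image under $\theta$ is therefore an abelian group generated by two elements. On the other hand, for each integral $A$ of trace zero, $\Gamma(m)$ contains an element congruent to $1+p^{2a-1}A$ modulo $p^{2a}$. Only the scalars are orthogonal to $\mathfrak{sl}(n,\F_p)$ under the trace form. So the images of these elements form an elementary abelian $p$-group of rank at least $n-2$. Hence $n\le4$.

\medskip
(b) In both cases the minimal polynomial of $g$ is quadratic. We may assume that $X:=\log u$ is non-zero, and that no proper non-zero subspace of $\Q^n$ is invariant under both $g$ and $X$. We first show that for $\rho$ the standard representation, or for $n=4$ possibly its exterior square, there are $e\ge1$, a vector $y$ and a functional $\eta$ with
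\begin{equation}\label{leading}
\rho(u^k)=k^e\big(y\eta+O(1/|k|)\big),\qquad\eta(y)=0,\qquad\eta(\rho(g)y)\ne0 .
\end{equation}

Suppose that $g=\lambda+a\alpha$. The vectors $X^ia$ span an invariant subspace, so they span $\Q^n$. Likewise the functionals $\alpha X^i$ span the dual space. Thus $X$ is a single Jordan block, and $X^{n-1}/(n-1)!=y\eta$ with $\eta(a)\ne0$ and $\alpha(y)\ne0$. Then $\eta(gy)=\eta(a)\alpha(y)\ne0$.

Now let $n=4$. For any subspace $E$, both $E+gE$ and $E\cap gE$ are $g$-invariant. We go through the Jordan types of $X$.
\begin{itemize}
\item Type $(2,1,1)$ cannot occur, since $E+gE$ would be invariant for $E=\operatorname{im}X$.
\item For type $(3,1)$, write $X^2/2=y\eta$. If $\eta(gy)=0$, then $Xgy$ lies in $\operatorname{im}X\cap\ker X=\Q y$, and $\Q y+\Q gy$ is invariant. So $\eta(gy)\ne0$.
\item For type $(2,2)$, put $E:=\ker X$. Then $E\cap gE$ is invariant, so it is zero.
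\item For type $(4)$, write $X^3/6=y\eta$ and put $E:=\ker X^2$. Suppose that $\eta(gy)=0$ and $E\cap gE\ne0$. The $g$-invariant space $E\cap gE$ is neither $E$ nor $\Q y$, so $E=\Q y\oplus(E\cap gE)$. Then $E+gE=E+\Q gy=\ker\eta$ is invariant, a contradiction. So $\eta(gy)\ne0$ or $E\cap gE=0$.
\end{itemize}
It remains to treat types $(2,2)$ and $(4)$ with $E\cap gE=0$. Here we take $\rho=\wedge^2$, in which $u$ has Jordan type $(3,1,1,1)$ or $(5,1)$. The leading coefficient of $\rho(u^k)$ is $y\eta$, where $y$ spans $\wedge^2E$ and $\eta$ is proportional to $x\mapsto y\wedge x$. Since $E\cap gE=0$, we get \eqref{leading}.

Every non-scalar power $\gamma$ of $g$ has the form $\beta_0+\beta g$ with $\beta\ne0$. The ratio $|\beta|/\|\gamma\|$ is bounded away from zero. Otherwise there would be a sequence with $\|\gamma\|\to\infty$ along which $\gamma/\|\gamma\|$ tends to a non-zero scalar, contrary to $\det\gamma=1$. The number $\eta(\rho(\gamma)y)$ equals $\eta(\rho(g)y)$ times $\beta$ or $\beta^2$, according to the choice of $\rho$. So there is $\varepsilon>0$ with
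$$|\eta(\rho(\gamma)y)|\ge\varepsilon\|\rho(\gamma)\|$$
for all such $\gamma$.

We finish by ping-pong. By the last inequality, there is a small ball $U$ around $[y]$ in real projective space whose images $\rho(\gamma)U$ stay uniformly away from $\ker\eta$. By \eqref{leading}, if $m$ is large and $|k|\ge m$, then every $\rho(u^k\gamma)$ maps $U$ into the concentric ball of half the radius. Hence no non-empty product of such elements $u^k\gamma$ is scalar. The image of $\langle g,u^m\rangle$ in $\PSL(n,\Z)$ is therefore a free product of two cyclic groups. It contains no copy of $\Z^2$, so its index is infinite. \qed

\end{document}
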